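\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\previewname}{}
\newtheorem*{previewinner}{\previewname}
\newenvironment{preview}[1]{\renewcommand{\previewname}{#1}\begin{previewinner}}{\end{previewinner}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ld}{L^2_{\mathrm{div}}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Sharp Mixing Rates and Uniqueness Thresholds\\ for Transport with Pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}
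\maketitle

\begin{abstract}
We determine how rough an incompressible drift may be before the transport of a divergence-free vector becomes ill-posed, and how fast such a vector can be mixed. Our estimates come from averaging the DiPerna--Lions commutator over scales, and they are attained by a wave travelling in $\log|x|$. We obtain (i) the Osgood condition as the exact threshold for well-posedness in $L^2$, with the optimal mixing rate; (ii) perfect mixing in finite time, and non-uniqueness, for a drift bounded in every $W^{1,p}$, $p<\infty$; (iii) an exponential mixing bound for more integrable solutions, with sharp exponents; (iv) non-uniqueness and loss of energy for the Stokes system with a drift in the Leray class; and (v) blow-up for the same system with a drift in $L^\infty_tL^d_x$.
\end{abstract}

\section{Introduction}

In this paper we settle whether the theory of transport by Sobolev vector fields survives the addition of a pressure. Given a divergence-free drift $u(x,t)$ on $\R^d\times[0,T]$, $d\ge2$, consider the \emph{passive vector} equation
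\begin{equation}\label{eq:PV}
\begin{cases}
\partial_t v+(u\cdot\nabla)v+\nabla\pi=\nu\Delta v,\qquad \nabla\cdot v=0,\\
v(x,0)=v_0(x).
\end{cases}
\end{equation}
We take $\nu=0$ unless stated otherwise. This is the linear problem underlying the Euler and Navier--Stokes equations, which are the case $v=u$. It is also the equation for each Els\"asser variable in ideal magnetohydrodynamics. It has been used as a model of turbulence \cite{AP,Kumar}, and its mixing problem was recently taken up by Kumar and Weber \cite{KW}.

For a passive scalar, a bound on $u$ in $L^1_tW^{1,p}_x$ gives uniqueness \cite{DL}. If $p>1$, it also limits mixing to an exponential rate \cite{CDL,Seis,IKX,Leger,HS}. Both facts rest on trajectories or on conservation of Lebesgue norms. Equation \eqref{eq:PV} cannot be solved along trajectories, and its only evident a priori bound is in $L^2$. To our knowledge it was open whether either fact extends to \eqref{eq:PV} for some $p<\infty$. We show that neither does, and we find the sharp statements that replace them.

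\medskip

Our starting point is an idea of Huysmans and Said \cite{HS}. For a mollifier $\varphi_\delta$, write the DiPerna--Lions commutator as
\[
R_\delta f=u\cdot\nabla(\varphi_\delta*f)-\varphi_\delta*\nabla\cdot(uf).
\]
They prove, from the Christ--Journ\'e estimates of \cite{SSS}, that $\int R_\delta f\,\frac{d\delta}{\delta}$ is bounded independently of the range of integration. Hence little can cross a long range of scales. This argument is well suited to \eqref{eq:PV}, because convolution preserves divergence-free fields and so the pressure drops out. It costs integrability of $f$, however, which we do not have. To stay in $L^2$ we change the measure $\frac{d\delta}{\delta}$.

Call a smooth function $\Theta:[0,\infty)\to[1,\infty)$ a \emph{weight} if $0\le\Theta'\le\Theta/2$, and put
\[
\omega(r)=r\,\Theta\Big(\log_+\frac1r\Big),\qquad [u]_\Theta=\sup_{x\ne y}\frac{|u(x)-u(y)|}{\omega(|x-y|)}.
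\]

\begin{preview}{Lemma \ref{lem:weighted}}
If $u$ is bounded and divergence-free, and $\varphi$ is a frequency cutoff, then
\[
\int_0^1\frac{|\langle R_\delta f,f\rangle|}{\Theta(\log\frac1\delta)}\,\frac{d\delta}{\delta}\le C\,[u]_\Theta\|f\|_{L^2}^2 .
\]
\end{preview}

In other words, the logarithm $s$ of the frequency of a solution moves at speed at most $C\Theta(s)$. The main new construction is a solution that moves at this speed while the drift is supported in a ball of radius $O(e^{-s})$. Such a drift is very small in Sobolev norms. We now describe the consequences.

\subsection{Well-posedness and mixing}

Set
\[
M(s)=\int_0^s\frac{ds'}{\Theta(s')},\qquad T_*=M(\infty),\qquad S=M^{-1}:[0,T_*)\to[0,\infty).
\]
Thus $\dot S=\Theta(S)$, and $T_*=\infty$ is the Osgood condition $\int_0^1dr/\omega(r)=\infty$. Our main result has two matching halves.

\begin{preview}{Theorem \ref{thm:wellposed}(a)}
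Suppose $T_*=\infty$, $u\in L^1_tL^\infty_x$ and $[u]_\Theta\in L^1_t$. Then \eqref{eq:PV} has exactly one weak solution for each divergence-free $v_0\in L^2$. It conserves energy, and for some $s_0=s_0(v_0)$,
\[
\|v(t)\|_{H^{-1}}\ge\tfrac15\|v_0\|_{L^2}\exp\Big(-S\Big(M(s_0)+C\int_0^t[u]_\Theta\Big)\Big).
\]
\end{preview}

\begin{preview}{Theorem \ref{thm:sharp}}
For every weight there is a smooth drift on $\R^d\times[0,T_*)$, with $u(t)$ supported in $\{|x|\le Ce^{-S(t)}\}$ and $|\nabla u|\le C\Theta(S(t))$, hence $[u]_\Theta\le C$, and a solution with
\[
\|v(t)\|_{L^2}=1,\qquad \|v(t)\|_{H^{-1}}\le Ce^{-S(t)}.
\]
If $T_*<\infty$, uniqueness fails for the time-reversed drift.
\end{preview}

For example, suppose that $\|u(t)\|_{W^{1,p}}\le Kp^\beta$ for all $t$ and all $p<\infty$. Scalars are then mixed at most exponentially, whatever the value of $\beta$. For vectors, the fastest decay of the $H^{-1}$ norm is as follows (Corollary \ref{cor:rates}):
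\[
\begin{array}{c|c|c}
0\le\beta<1&\beta=1&\beta>1\\\hline
\rule{0pt}{3ex}\exp\big(-ct^{1/(1-\beta)}\big)&\exp\big(-e^{ct}\big)&\text{zero in finite time}
\end{array}
\]
In the plane the extremal solutions are smooth. For $d\ge3$ we only obtain a datum in $L^2$.

The positive half is related to the losing estimates for almost Lipschitz drifts in \cite{BC,Danchin}, and the frequency localisation in its proof is of the kind used in \cite{CCFS}. Logarithmic averages of kernels also appear in \cite{BJ,Leger}. Osgood conditions for scalar transport are studied in \cite{AB,DF,CK}. What distinguishes \eqref{eq:PV} is that Sobolev regularity gives nothing beyond the modulus of continuity it implies. Repeating one motion at ever smaller scales is a familiar device \cite{Depauw,ACM}, but a scalar must then be stirred on a set of fixed volume. Here the pressure carries the energy across streamlines into a set of vanishing volume.

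\subsection{Solutions of higher integrability}

Concentration is the only obstruction to exponential bounds. If $p>1$ and $\frac1p+\frac2q=1$, the estimate of \cite{HS} gives
\[
\|v(t)\|_{H^{-1}}\ge\tfrac15\|v_0\|_{L^2}\exp\Big(-s_0-\frac{C_p}{\|v_0\|_{L^2}^2}\int_0^t\|\nabla u\|_{L^p}\|v\|_{L^q}^2\Big),
\]
see Theorem \ref{thm:wellposed}(b). Our planar solution attains this rate for all $p$ at once, up to the constant. It also shows that the H\"older relation between $p$ and $q$ cannot be relaxed (Proposition \ref{prop:holder}). For scalars, by contrast, uniqueness extends beyond the corresponding H\"older range \cite{Huysmans}.

\subsection{Drifts in the Leray class}

Now let $\nu=1$. The energy equality for Leray--Hopf solutions of the Navier--Stokes equations is classical under extra integrability such as $L^4_tL^4_x$, see \cite{Galdi}. It would follow in general if solutions of the linear problem \eqref{eq:PV} in the Leray class $L^\infty_tL^2_x\cap L^2_tH^1_x$ satisfied it for every drift in that class. The scalar version of this linear problem is well-posed, see \cite{BCC}. The vector version is not.

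\begin{preview}{Theorem \ref{thm:leray}}
For $d\ge3$ there are a drift in $C_tL^2_x\cap L^2_tH^1_x\cap L^1_tL^\infty_x$ and a smooth datum for which \eqref{eq:PV} has infinitely many solutions in the Leray class. All of them satisfy the strong energy inequality and violate the energy equality.
\end{preview}

The scaling of this example is that of the concentration scenarios in \cite{Tao,CL}, which use a modified nonlinearity or a rough force. Here the operator is the true one and there is no force, but $u\neq v$. We make no claim about the nonlinear equation.

\subsection{Critical drifts}

Scalar advection--diffusion with a divergence-free drift in $L^\infty_tL^d_x$, or even $L^\infty_tBMO^{-1}_x$, has H\"older continuous solutions \cite{SSSZ,FV}. For the system \eqref{eq:PV}, Silvestre and Vicol \cite{SV} propagate H\"older continuity for large critical drifts with a finite exponent in time, while the endpoint $L^\infty_t$ requires smallness. We show that some such restriction is necessary.

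\begin{preview}{Theorem \ref{thm:critical}}
Let $d\ge2$ and $q>d$. For every nonzero smooth divergence-free datum there is a drift in $L^\infty_tL^d_x$ for which the $L^q$ norm of the solution blows up in finite time.
\end{preview}

So there is no De Giorgi--Nash theory for the Stokes system with a large critical drift, and the $L^\infty_tL^3_x$ regularity theorem of \cite{ESS} has no linear counterpart. Adapting the drift to the datum is an idea used for scalars in \cite{CEIM}.

\subsection{Outline of the paper}

Section \ref{sec:estimates} contains the commutator estimates, the stability theorem and the lower bounds on mixing. In Section \ref{sec:collapse} we construct the travelling wave and deduce that these results are sharp. Section \ref{sec:viscous} treats $\nu=1$.

\section{Stability and mixing estimates}\label{sec:estimates}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing, and $\Ld$ for the divergence-free fields in $L^2$. Drifts are always divergence-free.

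\begin{definition}[Weak solution]
A weakly continuous map $v:[0,T]\to\Ld$ is a weak solution of \eqref{eq:PV} if $u\otimes v\in L^1_{\rm loc}(\R^d\times[0,T])$ and
\[
\langle v(t),\zeta\rangle=\langle v_0,\zeta\rangle+\int_0^t\langle v,(u\cdot\nabla)\zeta+\nu\Delta\zeta\rangle\,dt'
\]
for all $t$ and all divergence-free $\zeta\in C_c^\infty(\R^d)$.
\end{definition}

Below we always have $u\otimes v\in L^1_tL^r_x$ for some $1<r\le2$. By density, divergence-free fields in $C^1_tH^m_x$ are then admissible test functions when $m$ is large.

Fix a \emph{frequency cutoff} $\varphi$. By this we mean that $\hat\varphi(k)$ is smooth, radial and non-increasing in $|k|$, equals $1$ for $|k|\le1$, and vanishes for $|k|\ge2$. Put $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$, and let $R_\delta$ act on vectors componentwise. Since $\varphi$ is even,
\begin{equation}\label{eq:sym}
\langle R_\delta f,g\rangle=\langle g,u\cdot\nabla(\varphi_\delta*f)\rangle+\langle f,u\cdot\nabla(\varphi_\delta*g)\rangle ,
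\end{equation}
which is symmetric in $f$ and $g$. We quote the following estimate.

\begin{lemma}[Huysmans--Said {\cite[Proposition 4.1]{HS}}]\label{lem:HS}
Let $1<p,q\le\infty$ and $\frac1r=\frac1p+\frac1q$ with $1\le r<\infty$. If $u$ is divergence-free, then for all $0<\delta_1<\delta_2$,
\[
\Big\|\int_{\delta_1}^{\delta_2}R_\delta f\,\frac{d\delta}{\delta}\Big\|_r\le C_{p,q}\|\nabla u\|_p\|f\|_q ,
\]
where $C_{p,q}$ depends only on $p$, $q$, $d$ and $\varphi$.
\end{lemma}

The next lemma is its counterpart for functions that are only square integrable.

\begin{lemma}\label{lem:weighted}
Let $\Theta$ be a weight and let $u$ be bounded and divergence-free. For every $f\in L^2$,
\[
\int_0^\infty|\langle R_{e^{-s}}f,f\rangle|\,\frac{ds}{\Theta(s)}\le C\,[u]_\Theta\|f\|_2^2 ,
\]
where $C$ depends only on $d$ and $\varphi$.
\end{lemma}

\begin{proof}
In this proof $\lesssim$ hides constants depending on $d$ and $\varphi$. Normalise $[u]_\Theta=1$ and write $\delta=e^{-s}$. The function $\omega$ is non-decreasing and $\omega(r)/r$ is non-increasing, so
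\begin{equation}\label{eq:omega}
\int|\varphi_\varepsilon(y)|\,\omega(|y|)\,dy\lesssim\omega(\varepsilon)\qquad\text{for all }\varepsilon>0 .
\end{equation}
Split $f=\sum_{j\ge0}f_j$ by restricting $\hat f$ to $\{|k|<e\}$ for $j=0$, and to $\{e^j\le|k|<e^{j+1}\}$ for $j\ge1$. We claim that, for all $g\in L^2$,
\begin{equation}\label{eq:local}
|\langle R_\delta f_j,g\rangle|\lesssim\Theta(s)\,e^{-|j-s|/2}\|f_j\|_2\|g\|_2 .
\end{equation}

Suppose $j\le s+2$. Since $\nabla\cdot u=0$,
\[
R_\delta f_j(x)=\int\varphi_\delta(x-y)\,(u(x)-u(y))\cdot\nabla f_j(y)\,dy .
\]
By \eqref{eq:omega}, $\|R_\delta f_j\|_2\lesssim\omega(\delta)e^j\|f_j\|_2=\Theta(s)e^{j-s}\|f_j\|_2$, which gives \eqref{eq:local}.

Suppose $j>s+2$. Then $\varphi_\delta*f_j=0$, so only the second term of \eqref{eq:sym} remains. Let $\bar u=\varphi_{4e^{-j}}*u$. The product $\bar u\cdot\nabla(\varphi_\delta*g)$ has spectrum in $|k|\le\frac12e^j+2e^s<e^j$, so it is orthogonal to $f_j$. Also $\|u-\bar u\|_\infty\lesssim e^{-j}\Theta(j)$ by \eqref{eq:omega}. Therefore
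\[
|\langle R_\delta f_j,g\rangle|\lesssim\Theta(j)e^{s-j}\|f_j\|_2\|g\|_2 ,
\]
and \eqref{eq:local} follows from $\Theta(j)\le e^{(j-s)/2}\Theta(s)$.

By symmetry, \eqref{eq:local} applies to either argument of $\langle R_\delta f_j,f_{j'}\rangle$. Taking the geometric mean of the two bounds and summing,
\[
\frac{|\langle R_\delta f,f\rangle|}{\Theta(s)}\lesssim\Big(\sum_je^{-|j-s|/4}\|f_j\|_2\Big)^2\lesssim\sum_je^{-|j-s|/4}\|f_j\|_2^2 .
\]
Integration in $s$ finishes the proof.
\end{proof}

For a solution $v$, let
\[
E(s,t)=\langle\varphi_{e^{-s}}*v(t),v(t)\rangle
\]
be the energy below frequency $e^s$. It increases to $\|v(t)\|_2^2$ as $s\to\infty$. Averaging over scales as in \cite[Theorem 2.4]{HS} now bounds the energy that can pass between two scales.

\begin{theorem}[Stability]\label{thm:stability}
Let $v$ be a weak solution of \eqref{eq:PV} with $\nu=0$. Let $t,t'\in[0,T]$ and $0\le s_1<s_2$.
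\begin{enumerate}
\item[(a)] If $u\in L^1_tL^\infty_x$ and $[u]_\Theta\in L^1_t$, then
\[
E(s_1,t')\le E(s_2,t)+\frac{C}{M(s_2)-M(s_1)}\int_0^T[u]_\Theta\|v\|_2^2 .
\]
\item[(b)] If $1<p\le\infty$, $\frac1p+\frac2q=1$ and $\|u\|_{W^{1,p}}(1+\|v\|_q^2)\in L^1_t$, then
\[
E(s_1,t')\le E(s_2,t)+\frac{C_p}{s_2-s_1}\int_0^T\|\nabla u\|_p\|v\|_q^2 .
\]
\end{enumerate}
The constants depend only on $d$ and $\varphi$, and in (b) also on $p$.
\end{theorem}

\begin{proof}
In both cases $v$ is absolutely continuous in time with values in the dual of the divergence-free fields in $H^m$, for large $m$. Convolution with $\varphi_\delta$ is symmetric and smoothing, and it preserves divergence-free fields. Hence $E(s,\cdot)$ is absolutely continuous, and by \eqref{eq:sym},
\[
\partial_tE(s,t)=2\langle v,(u\cdot\nabla)(\varphi_\delta*v)\rangle=\langle R_\delta v,v\rangle,\qquad\delta=e^{-s}.
\]
For $s\in[s_1,s_2]$, monotonicity in $s$ gives
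\[
E(s_1,t')-E(s_2,t)\le E(s,t')-E(s,t)=\int_t^{t'}\langle R_{e^{-s}}v,v\rangle .
\]
For (a), integrate against $ds/\Theta(s)$ over $[s_1,s_2]$ and apply Lemma \ref{lem:weighted}. For (b), integrate against $ds$ and apply Lemma \ref{lem:HS}, in which $r$ is now the exponent conjugate to $q$.
\end{proof}

\begin{theorem}[Well-posedness and mixing]\label{thm:wellposed}
Let $\nu=0$ and $v_0\in\Ld$, and choose $s_0\ge0$ with $E(s_0,0)\ge\frac12\|v_0\|_2^2$.
\begin{enumerate}
\item[(a)] Suppose $T_*=\infty$, $u\in L^1_tL^\infty_x$ and $[u]_\Theta\in L^1_t$. There is exactly one weak solution. Its $L^2$ norm is constant, and
\[
\|v(t)\|_{H^{-1}}\ge\tfrac15\|v_0\|_2\exp\Big(-S\Big(M(s_0)+C\int_0^t[u]_\Theta\Big)\Big).
\]
\item[(b)] There is at most one weak solution satisfying the hypothesis of Theorem \ref{thm:stability}(b). Its $L^2$ norm is constant, and if $v_0\ne0$,
\[
\|v(t)\|_{H^{-1}}\ge\tfrac15\|v_0\|_2\exp\Big(-s_0-\frac{C_p}{\|v_0\|_2^2}\int_0^t\|\nabla u\|_p\|v\|_q^2\Big).
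\]
\end{enumerate}
\end{theorem}

\begin{proof}
Existence in (a) follows by taking a weak limit of Friedrichs approximations, which conserve the $L^2$ norm. In either part of Theorem \ref{thm:stability}, let $s_2\to\infty$ and then $s_1\to\infty$. This gives $\|v(t')\|_2\le\|v(t)\|_2$ for all $t$ and $t'$. So energy is conserved, and uniqueness follows by linearity.

Next apply Theorem \ref{thm:stability} on $[0,t]$ with $t'=0$ and $s_1=s_0$. Choose $s_2$ so that the error term equals $\frac14\|v_0\|_2^2$. Then
\[
\tfrac14\|v_0\|_2^2\le E(s_2,t)\le5e^{2s_2}\|v(t)\|_{H^{-1}}^2 ,
\]
which is the stated bound in both cases.
\end{proof}

\section{Collapsing solutions and sharpness}\label{sec:collapse}

To saturate Theorem \ref{thm:stability} we need a solution whose energy passes through every scale without loss. We look for one in the plane, with a drift that only rotates circles.

\begin{proposition}[A travelling wave in $\log|x|$]\label{prop:wave}
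There are a divergence-free $U\in C_c^\infty(\R^2;\R^2)$, a number $\lambda\in\R$ and smooth functions $\Psi,\Pi:\R^2\to\mathbb C$ with
\[
|\nabla^m\Psi(\xi)|+|\nabla^m\Pi(\xi)|\le C_m(1+|\xi|)^{-3-m}\qquad(m\ge0)
\]
such that the following holds. For $\sigma\in\R$ put $\Psi_\sigma=\Re(e^{i\lambda\sigma}\Psi)$, $\Pi_\sigma=\Re(e^{i\lambda\sigma}\Pi)$ and $V_\sigma=\nabla^\perp\Psi_\sigma$. Then $\|V_\sigma\|_2=1$ and
\begin{equation}\label{eq:profile}
\partial_\sigma V_\sigma+V_\sigma+\big((\xi+U)\cdot\nabla\big)V_\sigma+\nabla\Pi_\sigma=0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to an ODE.} Use polar coordinates $(r,\theta)$, put $y=\log r$, and take $\nabla^\perp=(-\partial_2,\partial_1)$. For a real function $W(y)$ and complex functions $a(y)$, $c(y)$, set
\[
U=\tfrac13(W-\lambda)\,\xi^\perp,\qquad\Psi=a\,e^{3i\theta},\qquad\Pi=\tfrac13(ic-\lambda a)\,e^{3i\theta}.
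\]
Then $V=\nabla^\perp\Psi=r^{-1}(-3ia\,e_r+a'e_\theta)e^{3i\theta}$. It suffices to solve
\[
(1+i\lambda)V+((\xi+U)\cdot\nabla)V+\nabla\Pi=0 .
\]
With $\Omega=\frac13(W-\lambda)$ and $P=\frac13(ic-\lambda a)$, the radial and angular components of this equation are
\[
-3ia'+3\lambda a+\Omega(9a-a')+P'=0,\qquad a''+i\lambda a'+3i\Omega(a'-a)+3iP=0 .
\]
Substituting for $\Omega$ and $P$, they become
\begin{equation}\label{eq:ode}
a'=b,\qquad b'=c-iW(b-a),\qquad c'=9b+iW(9a-b).
\end{equation}
Direct differentiation shows that $H=|b|^2+9|a|^2-2\Re(c\bar a)$ is constant along solutions. Where $W$ is constant, \eqref{eq:ode} has the solutions
\begin{equation}\label{eq:modes}
e^{3y}(1,\,3,\,9+2iW)\qquad\text{and}\qquad e^{-3y}(1,\,-3,\,9-4iW),
\end{equation}
and $H=0$ for both. We shall choose $W$ so as to connect the first to a multiple of the second.

\emph{Step 2: a connection with an impulse.} Write \eqref{eq:ode} as $Y'=(A+WN)Y$, where $Y=(a,b,c)$ and
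\[
AY=(b,\,c,\,9b),\qquad NY=(0,\,-i(b-a),\,i(9a-b)).
\]
The map $e^{\tau N}$ fixes $a$ and multiplies $b-a$ by $e^{-i\tau}$. Let $y_*=\frac13\log2$. For real $\kappa$, let $Y_\kappa=(1,3,9+36i\kappa)$. This is the value at $y=0$ of the first solution in \eqref{eq:modes} when $W=18\kappa$.

The first component of $e^{yA}Y_\kappa$ is $e^{3y}+4i\kappa(\cosh3y-1)$. So at $y=y_*$ we have $a=2+i\kappa$ and $b=6+9i\kappa$. For a vector $(a,b,c)$ with $a\neq0$, consider
\begin{equation}\label{eq:target}
\Big(\frac ba+3,\ \Im\frac ca+4\lambda\Big)\in\mathbb C\times\R .
\end{equation}
Let $G_0(\kappa,\tau,\lambda)$ be its value at $e^{\tau N}e^{y_*A}Y_\kappa$. The first component of $G_0$ is
\[
4\Big(1+e^{-i\tau}\,\frac{1+2i\kappa}{2+i\kappa}\Big).
\]
The squared modulus of the fraction is $(1+4\kappa^2)/(4+\kappa^2)$. It equals $1$ at $\kappa=1$ and has positive derivative there. The first component therefore has a non-degenerate zero in $(\kappa,\tau)$. It does not involve $\lambda$, while the second component has $\lambda$-derivative $4$. Hence $G_0$ has a non-degenerate zero.

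\emph{Step 3: smoothing the impulse.} Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Let $\psi\in C_c^\infty(-1,0)$ have integral $1$. For small $\varepsilon>0$, set
\[
W(y)=18\kappa\,\chi\Big(\frac y\varepsilon\Big)+\frac\tau\varepsilon\,\psi\Big(\frac{y-y_*}\varepsilon\Big)+\lambda\,\chi\Big(\frac{y_*-y}\varepsilon\Big).
\]
Solve \eqref{eq:ode} with $Y(0)=Y_\kappa$, and let $G_\varepsilon(\kappa,\tau,\lambda)$ be the value of \eqref{eq:target} at $Y(y_*)$.

The propagator over $[0,y_*-\varepsilon]$ is $e^{y_*A}+O(\varepsilon)$. On the remaining interval, in the variable $z=(y-y_*)/\varepsilon$, the equation reads $dY/dz=(\tau\psi(z)N+O(\varepsilon))Y$. Its propagator is $e^{\tau N}+O(\varepsilon)$. So the continuous maps $G_\varepsilon$ converge to $G_0$ uniformly near the zero found in Step 2. By Brouwer degree, $G_\varepsilon$ has a zero when $\varepsilon$ is small. Fix such an $\varepsilon$ and such a zero.

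At $y_*$ we now have $b=-3a$ and $\Im(c/a)=-4\lambda$, and $H=0$ forces $\Re(c/a)=9$. Since $W=18\kappa$ for $y\le0$ and $W=\lambda$ for $y\ge y_*$, the solution is a multiple of one of the modes \eqref{eq:modes} on each of these half-lines.

Near the origin, therefore, $U$ is linear and $\Psi,\Pi$ are multiples of $(\xi_1+i\xi_2)^3$. For $r\ge e^{y_*}$, $U$ vanishes and $\Psi,\Pi$ are multiples of $r^{-3}e^{3i\theta}$. This gives the smoothness and the decay. Each $\Psi_\sigma$ is a rotation of $\Psi_0\ne0$, so multiplying $\Psi$ and $\Pi$ by a constant makes $\|V_\sigma\|_2=1$.
\end{proof}

In the plane, \eqref{eq:profile} says that for any smooth function $s(t)$,
\begin{equation}\label{eq:planar}
u=\dot s\,e^{-s}U(e^sx),\qquad v=e^sV_s(e^sx),\qquad\pi=\dot s\,\Pi_s(e^sx)
\end{equation}
is an exact solution of \eqref{eq:PV}. In higher dimensions we place this solution in the cross-section of a thin tube, and use a linear strain to control the length of the tube.

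Put $n=d-2$ and write $x=(x',x'')\in\R^2\times\R^n$. Choose $h\in C_c^\infty(\{|x''|<1\})$ with $\|h\|_2=1$, and $\tilde h\in C_c^\infty(\R^n)$ equal to $1$ on the unit ball. Choose a divergence-free $Z\in C_c^\infty(\R^d)$ equal to $(\frac n2x',-x'')$ for $|x'|,|x''|\le1$, by cutting off an antisymmetric potential of this linear field. If $d=2$, take $h=\tilde h=1$ and $Z=0$.

\begin{lemma}[Thin tubes]\label{lem:tube}
Let $\sigma(t)$, $\ell(t)>0$ and $\Lambda(t)$ be smooth. Put $\rho=e^{-\sigma}\ell^{-n/2}$ and suppose $\rho\le\ell\le\Lambda$. With $\xi=x'/\rho$ and $\eta=x''/\ell$, define
\[
u=\dot\sigma\rho\,\tilde h(\eta)\,(U(\xi),0)-\frac{\dot\ell}{\ell}\,\Lambda Z\Big(\frac x\Lambda\Big),\qquad
\zeta=e^\sigma h(\eta)\,(V_\sigma(\xi),0),\qquad\pi=\dot\sigma e^\sigma\rho\,h(\eta)\Pi_\sigma(\xi).
\]
Then $u$ and $\zeta$ are divergence-free, $\|\zeta\|_2=1$, and $f=\partial_t\zeta+(u\cdot\nabla)\zeta+\nabla\pi$ satisfies
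\begin{equation}\label{eq:residual}
|f|+\rho|\nabla f|\le Ce^\sigma\,\frac\rho\ell\,\Big(|\dot\sigma|+\frac{|\dot\ell|}\ell\one_{|x'|\ge\Lambda}\Big)\frac{\one_{|\eta|\le1}}{(1+|\xi|)^3},
\end{equation}
with $C$ depending only on $d$. If $d=2$, then $f=0$.
\end{lemma}

\begin{proof}
Both fields are divergence-free by inspection. Since $dx=e^{-2\sigma}d\xi\,d\eta$, we have $\|\zeta\|_2=1$. Let $u^0$ be the drift obtained by replacing $\tilde h$ with $1$ and $Z(x)$ with $(\frac n2x',-x'')$. For $D=\partial_t+u^0\cdot\nabla$ we compute
\[
D\eta=0,\qquad D\xi=\dot\sigma\,(\xi+U(\xi)).
\]
By \eqref{eq:profile}, $D\zeta=-(\nabla_{x'}\pi,0)$. Hence
\[
f=(0,\nabla_{x''}\pi)+((u-u^0)\cdot\nabla)\zeta ,
\]
and both terms vanish if $d=2$. The first term obeys \eqref{eq:residual} by the decay of $\Pi$.

The second term is supported in $\{|x'|\ge\Lambda,\ |\eta|\le1\}$. On this set $|\xi|\ge\ell/\rho\ge1$, and for $m=0,1$,
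\[
\rho^m|\nabla^m(u-u^0)|\le C\frac{|\dot\ell|}\ell\,\rho|\xi|,\qquad
\rho^m|\nabla^{m+1}\zeta|\le Ce^\sigma\Big(\frac1{\rho|\xi|^5}+\frac1{\ell|\xi|^4}\Big)\le\frac{Ce^\sigma}{\ell|\xi|^4}.
\]
Multiplying these bounds gives \eqref{eq:residual}.
\end{proof}

We use the following special case twice. Given $\gamma\in(0,1]$ and an increasing function $s(t)\ge0$, take $\ell=\Lambda=e^{-s}$ and $\sigma=(1+\gamma+\frac n2)s$. Then $\rho=e^{-(1+\gamma)s}$, and
\begin{equation}\label{eq:family}
\begin{gathered}
\operatorname{supp}u(t)\subset\{|x|\le Ce^{-s}\},\qquad e^s|u|+|\nabla u|\le C\dot s,\\
\|f\|_2\le C\dot s\,e^{-\gamma s},\qquad\|\zeta\|_{H^{-1}}\le C\rho,\qquad\|\Delta\zeta\|_2\le C\rho^{-2}.
\end{gathered}
\end{equation}
The $H^{-1}$ bound holds because $\zeta=(\nabla_{x'}^\perp[\rho e^\sigma h(\eta)\Psi_\sigma(\xi)],0)$.

\begin{theorem}[Optimal mixing and non-uniqueness]\label{thm:sharp}
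Let $d\ge2$, $\nu=0$, and let $\Theta$ be a weight. There are a bounded drift $u\in C^\infty(\R^d\times[0,T_*))$ and a weak solution $v$ such that, for all $t<T_*$,
\begin{gather*}
\operatorname{supp}u(t)\subset\{|x|\le Ce^{-S(t)}\},\qquad\|\nabla u(t)\|_\infty\le C\Theta(S(t)),\qquad[u(t)]_\Theta\le C,\\
\|v(t)\|_2=1,\qquad\|v(t)\|_{H^{-1}}\le Ce^{-S(t)}.
\end{gather*}
The constant depends only on $d$. If $d=2$, then $v(t)\in\bigcap_mH^m$ for all $t<T_*$. If $T_*<\infty$, then \eqref{eq:PV} with drift $-u(x,T_*-t)$ has a nonzero weak solution with zero datum.
\end{theorem}

\begin{proof}
Use \eqref{eq:family} with $\gamma=1$ and $s=S(t)$, so that $\dot s=\Theta(s)$. The drift is bounded because $e^{-s}\Theta(s)\le\Theta(0)$. Moreover
\[
|u(x)-u(y)|\le C\Theta(s)\min\{|x-y|,e^{-s}\}\le C\omega(|x-y|),
\]
by the monotonicity of $\Theta$ when $|x-y|\le e^{-s}$, and of $\omega$ otherwise. If $d=2$, take $v=\zeta$.

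In general $u$ is Lipschitz on compact subintervals of $[0,T_*)$. Theorem \ref{thm:wellposed}(a) with constant weight, applied in both time directions, shows that the solution operator $\mathcal U(t)$ is an isometry of $\Ld$ onto itself. For $w_0\in\Ld$ we have
\[
\frac d{dt}\langle\mathcal U(t)w_0,\zeta(t)\rangle=\langle\mathcal U(t)w_0,f(t)\rangle .
\]
By duality, for $t<t'<T_*$,
\[
\|\mathcal U(t)^{-1}\zeta(t)-\mathcal U(t')^{-1}\zeta(t')\|_2\le\int_t^{t'}\|f\|_2\le Ce^{-S(t)}.
\]
So $\mathcal U(t')^{-1}\zeta(t')$ converges, as $t'\uparrow T_*$, to a unit vector $v_0$. The solution $v(t)=\mathcal U(t)v_0$ satisfies $\|v(t)-\zeta(t)\|_2\le Ce^{-S(t)}$. The $H^{-1}$ bound follows from \eqref{eq:family}.

If $T_*<\infty$, then $v(t)\rightharpoonup0$ as $t\uparrow T_*$. Since $u$ is bounded, $v(T_*-t)$, extended by zero at $t=0$, is a weak solution for the reversed drift.
\end{proof}

\begin{corollary}\label{cor:rates}
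Let $\beta\ge0$, and consider drifts with $\sup_t\sup_{1\le p<\infty}p^{-\beta}\|u(t)\|_{W^{1,p}}<\infty$.
\begin{enumerate}
\item[(a)] If $\beta\le1$, weak solutions are unique. For large $t$, every nonzero solution satisfies
\[
\|v(t)\|_{H^{-1}}\ge\exp\big(-ct^{1/(1-\beta)}\big)\ \ (\beta<1),\qquad\|v(t)\|_{H^{-1}}\ge\exp\big(-e^{ct}\big)\ \ (\beta=1),
\]
for some $c>0$. For a suitable drift and solution, the reverse inequality holds with another $c>0$.
\item[(b)] If $\beta>1$, some drift mixes a solution perfectly in finite time, and uniqueness fails for its time reversal.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\Theta(s)=(1+\frac s{2\beta})^\beta$, or $\Theta=1$ if $\beta=0$. Morrey's inequality
\[
|u(x)-u(y)|\le C_d|x-y|^{1-d/p}\|\nabla u\|_p
\]
holds uniformly for $p\ge2d$. Choosing $p=2d+\log_+\frac1{|x-y|}$ shows that $[u]_\Theta$ is bounded, and $u$ is bounded by Sobolev embedding. Conversely, the drift of Theorem \ref{thm:sharp} has $\|u\|_{W^{1,p}}\le C\Theta(S)e^{-dS/p}\le C_\beta p^\beta$. It remains to solve $\dot S=\Theta(S)$ and apply Theorems \ref{thm:wellposed}(a) and \ref{thm:sharp}.
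\end{proof}

\begin{remark}
Theorem \ref{thm:sharp} also holds on $\mathbb T^d$, with a datum in $L^2$. Start from a large value of $s$, and multiply $\Psi_\sigma(x'/\rho)$ and $\Pi_\sigma(x'/\rho)$ by a fixed cutoff in $x'$. All fields then fit in one period, and the additional error is $O(\dot s\rho^3)$ in $L^2$. The proof of Theorem \ref{thm:wellposed}(a) carries over with Fourier series.
\end{remark}

We turn to Theorem \ref{thm:wellposed}(b). If $\frac1{p_1}+\frac2{q_1}=1$ and $\frac1p+\frac2q=1$ with $p>1$, it gives uniqueness in $L^{q_1}_tL^q_x$ for drifts in $L^{p_1}_tW^{1,p}_x$. Both the rate and the exponents are optimal.

\begin{proposition}[Sharpness of the exponents]\label{prop:holder}
Let $d=2$ and $\nu=0$.
\begin{enumerate}
\item[(a)] If $\frac1p+\frac2q=1$ and $s$ is increasing, the solution \eqref{eq:planar} satisfies $\|\nabla u\|_p\|v\|_q^2=c_p\dot s$ and $\|v\|_{H^{-1}}\le Ce^{-s}$.
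\item[(b)] Let $\frac1{p_1}+\frac2{q_1}=1$ with $2<q_1<\infty$. If $p\ge1$, $q\ge2$ and $\frac1p+\frac2q>1$, there are a drift in $L^{p_1}_tW^{1,p}_x$ and a nonzero weak solution in $L^{q_1}_tL^q_x$ with zero datum.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling, $\|\nabla u\|_p=\dot se^{-2s/p}\|\nabla U\|_p$ and $\|v\|_q=e^{(1-2/q)s}\|V_0\|_q$. The $H^{-1}$ bound follows from $v=\nabla^\perp[\Psi_s(e^sx)]$. This proves (a).

For (b), choose $\mu$ with $q_1(1-\frac2q)<\mu<\frac{q_1}p$. Solve $\dot s=e^{\mu s}$ with $s(0)=0$, so that $s\to\infty$ in finite time. Then $u\in L^1_tL^\infty_x$, and
\[
\int\|u\|_{W^{1,p}}^{p_1}dt\le C\int_0^\infty e^{2p_1(\frac\mu{q_1}-\frac1p)s}ds<\infty,\qquad
\int\|v\|_q^{q_1}dt\le C\int_0^\infty e^{(q_1(1-\frac2q)-\mu)s}ds<\infty .
\]
Now reverse time.
\end{proof}

\section{The Stokes system with drift}\label{sec:viscous}

In this section $\nu=1$. We recall the standard theory for a bounded drift. Solutions in the Leray class exist, are unique, and satisfy the energy equality. If a force $g$ is added, the $L^2$ norm grows by at most $\int\|g\|_2\,dt$. If all spatial derivatives of the drift are bounded, every $H^m$ norm is propagated.

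For $d\ge3$, the collapse can be made faster than diffusion while the drift keeps finite energy.

\begin{theorem}[Drifts in the Leray class]\label{thm:leray}
Let $d\ge3$. There are $T>0$, a divergence-free datum in $\bigcap_mH^m$ prescribed at time $-T$, and a drift
\[
u\in C([-T,T];L^2)\cap L^2(-T,T;H^1)\cap L^1(-T,T;L^\infty),
\]
smooth for $t\neq0$, for which \eqref{eq:PV} has distinct weak solutions $v^\theta\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $|\theta|\le\frac12$. Each satisfies the energy equality on compact intervals not containing $0$, and
\[
\|v^\theta(t)\|_2^2+2\int_{t'}^t\|\nabla v^\theta\|_2^2\le\|v^\theta(t')\|_2^2-\tfrac12\qquad\text{for }t'<0\le t .
\]
\end{theorem}

\begin{proof}
For $t<0$, use \eqref{eq:family} with $\gamma=\frac1{16}$ and $t=-\frac49e^{-9s/4}$, so that $\dot s=e^{9s/4}$. For $t>0$, put $u(t)=-u(-t)$, $\zeta(t)=\zeta(-t)$ and $\pi(t)=-\pi(-t)$. Let $u(0)=0$. Since $d\ge3$,
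\[
\|u\|_2\le Ce^{-s/4},\qquad\int\|\nabla u\|_2^2\,dt\le C\int e^{-3s/4}ds,\qquad\int\|u\|_\infty\,dt\le C\int e^{-s}ds ,
\]
so $u$ is in the stated class. The error $g=\partial_t\zeta+(u\cdot\nabla)\zeta+\nabla\pi-\Delta\zeta$ satisfies
\[
\int\|g\|_2\,dt\le C\int\big(e^{-s/16}+e^{17s/8-9s/4}\big)\,ds .
\]
We can therefore fix $T$ so that $\int_{-T}^T\|g\|_2\le\frac1{10}$. Note that $\zeta(t)\rightharpoonup0$ as $t\to0$.

\emph{Before the collapse.} Let $v$ be the solution on $[-T,0)$ with $v(-T)=\zeta(-T)$. Then $\|v-\zeta\|_2\le\frac1{10}$. Since $u\in L^1_tL^\infty_x$, there is a weak limit $v(0)$, and $\|v(0)\|_2\le\frac1{10}$. As $\|v(t)\|_2$ is non-increasing and at least $\frac9{10}$,
\[
J:=\lim_{t\uparrow0}\|v(t)\|_2^2-\|v(0)\|_2^2\ge\tfrac45 .
\]

\emph{After the collapse.} Solve from $v(0)$ with drift $u\one_{t>1/j}$, and pass to a weak limit as $j\to\infty$. This gives a solution $w$ on $[0,T]$ in the Leray class with $\|w(t)\|_2\le\|v(0)\|_2$. In particular $w(t)\to v(0)$ strongly as $t\downarrow0$.

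Next solve with drift $u$ on $[1/j,T]$ from the datum $\zeta(1/j)$. These solutions are bounded in the Leray class, and their equations give compactness in the space of weakly continuous paths on compact subsets of $(0,T]$. A limit $z$ satisfies
\[
\|z(t)-\zeta(t)\|_2\le\int_0^t\|g\|_2 .
\]
So $z(t)\rightharpoonup0$ and $\|z(t)\|_2\to1$ as $t\downarrow0$. Thus $z$ is a weak solution on $[0,T]$ with zero datum.

Define $v^\theta=v$ for $t\le0$ and $v^\theta=w+\theta z$ for $t>0$. These are distinct weak solutions. They satisfy the energy equality away from $t=0$, because $u$ is locally bounded there. Finally, $\|v^\theta(t)\|_2^2\to\|v(0)\|_2^2+\theta^2$ as $t\downarrow0$. The energy lost across $t=0$ is therefore at least $J-\theta^2\ge\frac12$.
\end{proof}

For a drift in $L^\infty_tL^d_x$ the collapse runs at parabolic speed, and the errors are no longer summable over scales. We instead use the approximate solution as a test function, and re-centre the drift each time a suitable norm of the solution doubles.

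\begin{theorem}[Critical drifts]\label{thm:critical}
Let $d\ge2$ and $d<q<\infty$. There is $K=K(d,q)$ with the following property. For every nonzero divergence-free $v_0\in\bigcap_mH^m$ there are $T<\infty$ and a drift $u$ such that:
\begin{enumerate}
\item[(a)] $\|u(t)\|_d\le K$ for all $t<T$, and $u$ and all its spatial derivatives are bounded on compact subintervals of $[0,T)$;
\item[(b)] the solution $v\in C([0,T);\bigcap_mH^m)$ of \eqref{eq:PV} satisfies $\sup_{t<T}\|v(t)\|_q=\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Here $\lesssim$ hides constants depending on $d$ and $q$. Put $\alpha=d/q\in(0,1)$.

\emph{Step 1: a norm detected by one profile.} Let $\zeta_0=h(x'')(V_0(x'),0)$. This field is divergence-free and has mean zero, and $(1+|x|)\zeta_0$ and $\nabla\zeta_0$ are integrable. For $x_0\in\R^d$, $r>0$ and $Q\in O(d)$, define
\[
c_v(x_0,r,Q)=\int v(x_0+rQx)\cdot Q\zeta_0(x)\,dx,\qquad\mathcal N(v)=\sup_{x_0,r,Q}r^\alpha|c_v(x_0,r,Q)| .
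\]
By H\"older's inequality,
\begin{equation}\label{eq:Nupper}
\mathcal N(v)\lesssim\|v\|_q,\qquad|c_v(x_0,r,Q)|\lesssim r^{-d/2}\|v\|_2 .
\end{equation}
We claim that, for $v\in\Ld$ and $g\in W^{1,1}\cap L^2$,
\begin{equation}\label{eq:norming}
|\langle v,g\rangle|\le C_0\,\mathcal N(v)\,|g|_\alpha,\qquad\text{where }|g|_\alpha:=\|g\|_1^{1-\alpha}\|\nabla g\|_1^\alpha .
\end{equation}

This follows from Calder\'on's reproducing formula. The matrix
\[
m(k)=\int_0^\infty\!\!\int_{O(d)}Q\hat\zeta_0(rQ^{-1}k)\otimes\overline{Q\hat\zeta_0(rQ^{-1}k)}\,dQ\,\frac{dr}r
\]
is finite, non-negative and nonzero. It is homogeneous of degree zero, is equivariant under $O(d)$, and annihilates $k$. It is therefore a fixed positive multiple of the projection onto $k^\perp$. By Plancherel's theorem, $\langle v,g\rangle$ is a fixed multiple of $\iiint c_vc_g\,dx_0\,dQ\,\frac{dr}r$. Now
\[
|c_v|\le r^{-\alpha}\mathcal N(v),\qquad\int|c_g|\,dx_0\lesssim\min\{\|g\|_1,\,r\|\nabla g\|_1\},
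\]
the latter because $\zeta_0$ has mean zero. Integrating in $r$ gives \eqref{eq:norming}.

\emph{Step 2: a drift that doubles the norm.} Fix $\varepsilon=1/(16C_0)$. We apply Lemma \ref{lem:tube} for $t\in[0,1]$, with constant $\Lambda\ge L\ge1$. On $[0,\frac12]$, keep $\sigma=0$ and increase $\ell$ from $1$ to $L$. On $[\frac12,1]$, keep $\ell=L$ and increase $\sigma$ from $0$ to $\sigma_1$. Then $\zeta(0)=\zeta_0$, and $\rho\le1\le\ell$ throughout. Using \eqref{eq:residual} and $dx=e^{-2\sigma}d\xi\,d\eta$, we find
\[
\int_0^{1/2}|f|_\alpha\,dt\le\frac{C(L)}\Lambda,\qquad
\int_{1/2}^1|f|_\alpha\,dt\lesssim\int_0^{\sigma_1}\frac{e^{-\sigma}\rho^{1-\alpha}}L\,d\sigma\le\frac1L,\qquad
|\zeta(1)|_\alpha\lesssim L^{\frac{\alpha n}2}e^{-(1-\alpha)\sigma_1}.
\]
Choose $L$, then $\sigma_1$ and $\Lambda$ large, and finally $\tau>0$ small, so that
\[
|\zeta(1)|_\alpha\le\varepsilon,\qquad\int_0^1|f|_\alpha\,dt\le\varepsilon,\qquad\tau\int_0^1|\Delta\zeta|_\alpha\,dt\le\varepsilon .
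\]
Let $u_*(x,t)=\tau^{-1}u(x,t/\tau)$ for $t\in[0,\tau]$. It is smooth and compactly supported, and we set $K=\sup_t\|u_*(t)\|_d$. For a solution $v$ with this drift,
\[
\frac d{dt}\langle v(t),\zeta(t/\tau)\rangle=\langle v(t),\tau^{-1}f(t/\tau)+\Delta\zeta(t/\tau)\rangle .
\]
Integrating over $[0,\tau]$ and using \eqref{eq:norming} on each of the three terms,
\begin{equation}\label{eq:double}
|\langle v(0),\zeta_0\rangle|\le\tfrac3{16}\sup_{0\le t\le\tau}\mathcal N(v(t)).
\end{equation}

\emph{Step 3: iteration.} Put $t_0=0$, and suppose the drift has been defined up to time $t_j$. Let $\mathcal N_j=\mathcal N(v(t_j))$. By \eqref{eq:norming}, $\mathcal N_0>0$. Choose $(x_j,r_j,Q_j)$ with
\[
r_j^\alpha|c_{v(t_j)}(x_j,r_j,Q_j)|\ge\tfrac12\mathcal N_j ,
\]
and continue with the drift
\[
u(x,t)=\frac1{r_j}Q_j\,u_*\Big(\frac{Q_j^{-1}(x-x_j)}{r_j},\frac{t-t_j}{r_j^2}\Big).
\]
Its $L^d$ norm is at most $K$. The field $r_j^\alpha Q_j^{-1}v(x_j+r_jQ_jx,\,t_j+r_j^2t)$ solves \eqref{eq:PV} with drift $u_*$, and this change of variables preserves $\mathcal N$. By \eqref{eq:double}, there is a time $t_{j+1}\in(t_j,t_j+\tau r_j^2]$ with $\mathcal N_{j+1}\ge2\mathcal N_j$. We stop at that time and repeat.

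The $L^2$ norm of $v$ does not increase, so \eqref{eq:Nupper} gives
\[
2^{j-1}\mathcal N_0\lesssim r_j^{\alpha-d/2}\|v_0\|_2 .
\]
Since $\alpha<d/2$, the radii $r_j$ are bounded by a decaying geometric sequence. Hence $T=\lim t_j$ is finite, while $\|v(t_j)\|_q\gtrsim2^j\mathcal N_0\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ACM} G.~Alberti, G.~Crippa, A.~L.~Mazzucato, Exponential self-similar mixing by incompressible flows, \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem{AB} L.~Ambrosio, P.~Bernard, Uniqueness of signed measures solving the continuity equation for Osgood vector fields, \emph{Rend. Lincei Mat. Appl.} 19 (2008).
\bibitem{AP} I.~Arad, I.~Procaccia, Spectrum of anisotropic exponents in hydrodynamic systems with pressure, \emph{Phys. Rev. E} 63 (2001).
\bibitem{BC} H.~Bahouri, J.-Y.~Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides, \emph{Arch. Ration. Mech. Anal.} 127 (1994).
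\bibitem{BCC} P.~Bonicatto, G.~Ciampa, G.~Crippa, Weak and parabolic solutions of advection--diffusion equations with rough velocity fields, \emph{J. Evol. Equ.} 24 (2024).
\bibitem{BJ} D.~Bresch, P.-E.~Jabin, Global existence of weak solutions for compressible Navier--Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, \emph{Ann. of Math.} 188 (2018).
\bibitem{CCFS} A.~Cheskidov, P.~Constantin, S.~Friedlander, R.~Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, \emph{Nonlinearity} 21 (2008).
\bibitem{CL} A.~Cheskidov, X.~Luo, Anomalous dissipation, anomalous work, and energy balance for the Navier--Stokes equations, \emph{SIAM J. Math. Anal.} 53 (2021).
\bibitem{CK} R.~Colombo, A.~Kumar, Sharpness of the Osgood criterion for the continuity equation with divergence-free vector fields, arXiv:2601.12096.
\bibitem{CDL} G.~Crippa, C.~De Lellis, Estimates and regularity results for the DiPerna--Lions flow, \emph{J. Reine Angew. Math.} 616 (2008).
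\bibitem{CEIM} G.~Crippa, T.~Elgindi, G.~Iyer, A.~L.~Mazzucato, Growth of Sobolev norms and loss of regularity in transport equations, \emph{Phil. Trans. R. Soc. A} 380 (2022).
\bibitem{Danchin} R.~Danchin, Estimates in Besov spaces for transport and transport-diffusion equations with almost Lipschitz coefficients, \emph{Rev. Mat. Iberoam.} 21 (2005).
\bibitem{Depauw} N.~Depauw, Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan, \emph{C. R. Math. Acad. Sci. Paris} 337 (2003).
\bibitem{DF} G.~De Philippis, L.~Franchi, Osgood meets Ambrosio--DiPerna--Lions, arXiv:2607.28118.
\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{ESS} L.~Escauriaza, G.~Seregin, V.~\v Sver\'ak, $L_{3,\infty}$-solutions of Navier--Stokes equations and backward uniqueness, \emph{Russian Math. Surveys} 58 (2003).
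\bibitem{FV} S.~Friedlander, V.~Vicol, Global well-posedness for an advection--diffusion equation arising in magneto-geostrophic dynamics, \emph{Ann. Inst. H. Poincar\'e C} 28 (2011).
\bibitem{Galdi} G.~P.~Galdi, On the energy equality for distributional solutions to Navier--Stokes equations, \emph{Proc. Amer. Math. Soc.} 147 (2019).
\bibitem{Huysmans} L.~Huysmans, The sharp well-posedness threshold for transport and applications to fluid equations, arXiv:2612.05928.
\bibitem{HS} L.~Huysmans, A.~R.~Said, A unified approach to mixing and regularity for passive scalar transport by Sobolev vector fields, arXiv preprint (2024).
\bibitem{IKX} G.~Iyer, A.~Kiselev, X.~Xu, Lower bounds on the mix norm of passive scalars advected by incompressible enstrophy-constrained flows, \emph{Nonlinearity} 27 (2014).
\bibitem{Kumar} A.~Kumar, Almost anomalous dissipation in advection-diffusion of a divergence-free passive vector, arXiv preprint (2024).
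\bibitem{KW} A.~Kumar, F.~Weber, Mixing and small-scale formation in a passive divergence-free vector field, arXiv:2605.12883.
\bibitem{Leger} F.~L\'eger, A new approach to bounds on mixing, \emph{Math. Models Methods Appl. Sci.} 28 (2018).
\bibitem{SSS} A.~Seeger, C.~K.~Smart, B.~Street, Multilinear singular integral forms of Christ--Journ\'e type, \emph{Mem. Amer. Math. Soc.} 257 (2019).
\bibitem{Seis} C.~Seis, Maximal mixing by incompressible fluid flows, \emph{Nonlinearity} 26 (2013).
\bibitem{SSSZ} G.~Seregin, L.~Silvestre, V.~\v Sver\'ak, A.~Zlato\v s, On divergence-free drifts, \emph{J. Differential Equations} 252 (2012).
\bibitem{SV} L.~Silvestre, V.~Vicol, H\"older continuity for a drift-diffusion equation with pressure, \emph{Ann. Inst. H. Poincar\'e C} 29 (2012).
\bibitem{Tao} T.~Tao, Finite time blowup for an averaged three-dimensional Navier--Stokes equation, \emph{J. Amer. Math. Soc.} 29 (2016).
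\end{thebibliography}

\end{document}
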